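\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\A{\mathbf{A}}
\def\B{\mathbf{B}}
\def\J{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\M{\overline{\mathcal{M}}}
\def\ev{\operatorname{ev}}
\def\ft{\operatorname{ft}}
\def\End{\operatorname{End}}
\def\Frac{\operatorname{Frac}}
\def\Li{\operatorname{Li}}
\def\tw{\mathrm{tw}}
\def\fake{\mathrm{fake}}
\def\virt{\mathrm{virt}}

\title{Dilogarithms and the Habiro Ring\\ in the Quantum K-Theory of Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

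\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that the dilogarithmic structure of three-dimensional gauge theories is present in the genus-zero quantum K-theory of every smooth projective variety, with every level structure. Each eigenvalue of quantum multiplication has a potential satisfying Ooguri--Vafa integrality away from finitely many primes. For a simple eigenvalue with integer coefficients, the potential is an integral combination of dilogarithms, with no prime inverted. We also prove that the spectrum is $K_2$-Lagrangian up to torsion and infinitely divisible classes, and that the $q$-difference module splits along its eigenvalues over a Habiro ring. No mirror formula or presentation of the target is used.
\end{abstract}

\noindent{\bf\small Keywords:} {\it\small quantum K-theory, level structures, Ooguri--Vafa integrality, $K_2$-Lagrangians, Habiro ring}

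\section{Introduction}

\subsection{Some background}

Quantum K-theory \cite{GiventalWDVV,Lee} attaches to a smooth projective variety $X$ a system of $q$-difference equations in the Novikov variables \cite{GL,GT,IMT}. At $q=1$, the matrices of the system become operators of quantum multiplication. Ruan and Zhang \cite{RZ} enriched the theory by level structures. Yan \cite{Yan} showed that these enter the K-theoretic quantum Serre duality, and that they can be reached from invertible twistings.

When $X$ is a quotient of a vector space, the theory is expected to be that of a three-dimensional gauge theory \cite{JM}. The eigenvalues of quantum multiplication then solve Bethe equations, whose potential is built from dilogarithms \cite{NS}. This shape of the potential has strong arithmetic consequences. Kontsevich--Soibelman \cite{KS} and Schwarz--Vologodsky--Walcher \cite{SVW} proved, for series of $q$-hypergeometric type and their classical limits, the integrality predicted by Ooguri--Vafa \cite{OV}. The Steinberg relation makes the spectrum $K_2$-Lagrangian, a condition tied to quantizability in the work of Kontsevich \cite{Kon} and Gukov--Su{\l}kowski \cite{GS}. More recently, Garoufalidis--Scholze--Wheeler--Zagier \cite{GSWZ} found that the expansions of Nahm sums at different roots of unity are glued by Frobenius, which led them to the Habiro ring of a number field. Wagner \cite{Wagner} defined the relative version of this ring, and Garoufalidis--Wheeler \cite{GW} connected the subject with the $q$-difference equation of the quintic.

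The series in these works come with an explicit formula. For a general target there is neither a gauge theory nor such a formula, and the definition through stable maps gives no hint of a dilogarithm. The closest geometric statement known to us is Givental's solution of the point target \cite[Theorem 2]{GiventalX}, which applies by localization to torus actions with isolated fixed points \cite{GiventalII}. Our aim is to show that the arithmetic structure belongs to quantum K-theory itself.

\subsection{Main theorems}

Let $X$ be any smooth complex projective variety, and let $K$ be its topological $K^0$ modulo torsion. Fix any level structure $(E,l)$. We work over $\Lambda=\Z[[Q_1,\dots,Q_n]]$, where the $Q_i$ are the Novikov variables together with any number of parameters of the big permutation-invariant theory. Quantum K-theory gives commuting operators
\[
\A_i=A_i(q)\,q^{Q_i\partial_{Q_i}},\qquad A_i(q)\in\End(K)\otimes\Z[q][[Q]],
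\]
see Section \ref{Preliminaries}. A \emph{vacuum} is a joint eigenvalue $x=(x_1,\dots,x_n)$ of the matrices $A_i(1)$ in an algebraic closure of $\Frac\Lambda$. Its \emph{multiplicity} is the dimension of the joint generalized eigenspace.

A \emph{monomial substitution} is a change of variables $Q_i=\prod_j t_j^{M_{ij}}$, where $M$ is a non-singular matrix of non-negative integers. There always exist such a substitution, a number field $L$ and an integer $N\geq1$ for which all $x_i$ lie in $1+(t)\cO_L[1/N][[t]]$ (Lemma \ref{Chart}).

\begin{maintheorem}[Ooguri--Vafa integrality]\label{MainA}
Let $x$ be a vacuum of multiplicity $r$, and take any monomial substitution, $L$ and $N$ such that $x_i\in\cO_L[1/N][[t]]$ for all $i$.
\begin{itemize}
\item[(i)] There is a unique $W\in L[[t]]$ with $W(0)=0$ and $dW=\sum_i\log x_i\;d\log Q_i$.
\item[(ii)] Let $p\nmid N$ be unramified in $L$, and let $\varphi$ be the Frobenius automorphism of $\cO_L\otimes\Z_p$, acting on coefficients. Then
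\[
r\left(W(t)-p^{-2}\,W^{\varphi}(t^p)\right)\in(\cO_L\otimes\Z_p)[[t]].
\]
\item[(iii)] If $L=\Q$, then
\[
rW=\sum_{d\in\Z_{\geq0}^n\setminus0}\Omega_d\,\Li_2(t^d),\qquad\Omega_d\in\Z[1/N].
\]
\end{itemize}
\end{maintheorem}

In the language of \cite{SVW}, $rW$ is a 2-function. The case $N=1$ is allowed. In particular, the primes modulo which $x$ collides with another vacuum need not be inverted.

The next theorem is an intrinsic counterpart, which needs no expansion.

\begin{maintheorem}[$K_2$-Lagrangian property]\label{MainB}
Let $x$ be a vacuum of multiplicity $r$, and let $F=(\Frac\Lambda)(x_1,\dots,x_n)$. For every $m\geq1$,
\[
r\sum_{i=1}^n\{x_i,Q_i\}\ \in\ m\cdot K_2\big(F(\zeta_m)\big),
\]
where $\zeta_m$ is a primitive $m$-th root of unity.
\end{maintheorem}

For a suitable non-zero $\delta\in\Lambda$, the ring $R=\Lambda[x_1,\dots,x_n][1/\delta]$ is \'etale over $\Lambda$. An element of its Habiro ring $\cH_R$ is a collection of power series, one at each root of unity, which agree $p$-adically after a Frobenius twist (Definition \ref{HabiroRing}).

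\begin{maintheorem}[Splitting over the Habiro ring]\label{MainC}
Let $x$ be a vacuum of multiplicity $r$. For a suitable $\delta$, the projector onto its generalized eigenspace is the value at $q=1$ of a canonical idempotent
\[
\Pi\in\End(K)\otimes\cH_R
\]
of trace $r$, which commutes with all the $\A_i$.
\end{maintheorem}

\subsection{Idea of proof and the curvature at roots of unity}

When $q$ is a root of unity of order $m$, the operators $\A_i^m$ are linear. They are called the curvatures. The geometric step, in Section \ref{Curvature}, shows that their joint spectrum is that of the $A_i(1)$ with $Q$ replaced by $Q^m$. For quasimaps to Nakajima varieties, a statement of this kind is due to Koroteev--Smirnov \cite{KoSm}; see also Bai--Lee \cite{BL}. We derive it for every target from the adelic characterization \cite{GT,GiventalX}. Level structures are reached from two Euler-type twistings, an idea taken from \cite{Yan}. We use globally generated bundles, so that the twisting is polynomial in its parameters and $E$ need not be a combination of line bundles.

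The remaining steps compare this identity with the fact that Euler characteristics are integers. On the top exterior power of a generalized eigenspace, the identity says that $x_i(Q^m)^r$ is the norm of an integral series. The main arithmetic observation, Lemma \ref{NormLemma}, is that being such a norm doubles the exponent in Dwork's congruences. This gives Theorem \ref{MainA}. The same eigenspace is a small module over a quantum torus, which gives Theorem \ref{MainB}. The use of Azumaya algebras here follows the theory of $p$-supports \cite{Kon}, whose ordinary Lagrangian property was extended to $q$-difference modules by Etingof \cite{Etingof}. Finally, the spectral cover at $\zeta_m$ is the pull-back of the one at $q=1$ along $Q\mapsto Q^m$. These pull-backs are exactly the pieces from which $\cH_R$ is glued, and Theorem \ref{MainC} follows.

\subsection{Quantum dilogarithms and the scope of the results}

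In Section \ref{AllOrders} we quantize Theorem \ref{MainA} for a simple rational eigenvalue along a one-parameter subgroup. To all orders in $q-1$, the corresponding formal solution is a product of quantum dilogarithms, a power of $t$, and a series with coefficients in $\Z[1/N]$ (Theorem \ref{WKB}).

We do not claim that the sum in Theorem \ref{MainA} is finite, or that the symbol in Theorem \ref{MainB} is torsion. No semisimplicity is assumed, but the three theorems concern eigenvalues, so they carry no information when all $A_i(1)$ are unipotent.

\section{Preliminaries}\label{Preliminaries}

Fix line bundles $P_1,\dots,P_\rho$ whose inverses are ample and form a basis of the rational N\'eron--Severi group. For a curve class $d$, put $d_i=-\langle c_1(P_i),d\rangle\geq0$ and $Q^d=\prod_{i\leq\rho}Q_i^{d_i}$. The variables $Q_{\rho+1},\dots,Q_n$ are parameters, and we set $P_i=\cO_X$ for $i>\rho$. We fix an input $\tau$, a power series in the parameters without constant term, whose coefficients are algebraic K-classes. The small theory is the case $n=\rho$, $\tau=0$.

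The Adams operations act by $\Psi^m(Q_i)=Q_i^m$. We write $\sigma_i=q^{Q_i\partial_{Q_i}}$, and $\Phi_m$ for the $m$-th cyclotomic polynomial.

\subsection{Big $\J$-function and level structures}

The big $\J$-function of the permutation-invariant theory is
\[
\J(\mathbf t)=1-q+\mathbf t+\sum_{d,k,\alpha}Q^d\phi^\alpha\Big\langle\frac{\phi_\alpha}{1-qL_0},\mathbf t(L_1),\dots,\mathbf t(L_k)\Big\rangle^{S_k}_{0,k+1,d},
\]
where $\phi_\alpha,\phi^\alpha$ are dual bases and the $L_j$ are the cotangent lines. Its image is denoted by $\cL^X$. Adjoin a variable $\epsilon$ with $\epsilon^2=0$ and $\Psi^m\epsilon=0$ for $m>1$. The fundamental solution $T$ is defined by
\[
\J(\tau+\epsilon\phi)=\J(\tau)+\epsilon\,T\phi .
\]

For an algebraic K-class $E$, let $E_{0,k,d}=\ft_*\ev^*E$ be the index class on $\M_{0,k}(X,d)$. The level structure $(E,l)$ multiplies the virtual structure sheaf by $\det^{-l}(E_{0,k,d})$ and twists the pairing by $\det^{-l}E$. Replacing $E$ by $lE$, we assume $l=1$. The fundamental solution with level structure is
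\begin{equation}\label{DefT}
T\phi=\phi+\sum_{(d,k)\neq(0,0)}Q^d\,\ev_{0*}\left(\frac{\cO^{\virt}\otimes\mathcal D}{1-qL_0}\otimes\ev_1^*\phi\otimes\bigotimes_{j=2}^{k+1}\ev_j^*\tau\right),
\end{equation}
where the push-forward is from $[\M_{0,k+2}(X,d)/S_k]$ and
\[
\mathcal D=(-1)^{\langle c_1(E),d\rangle}\,{\det}^{-1}\big(E_{0,k+2,d}-\ev_0^*E\big).
\]
Our sign amounts to replacing $Q^d$ by $(-1)^{\langle c_1(E),d\rangle}Q^d$ in the convention of \cite{RZ}. The choice matters, because $\Psi^2$ does not commute with this replacement.

We have $T\equiv1$ modulo $(Q)$, and each coefficient of $T$ is a rational function of $q$ with poles only at roots of unity. Its Taylor coefficients at $q=0$ are given by kernels in the algebraic K-group of $X\times X$, so they lie in $\End(K)$. Following \cite{IMT}, put
\[
A_i(q)=T^{-1}P_i\,\sigma_i(T),\qquad \A_i=A_i\sigma_i=T^{-1}\circ P_i\sigma_i\circ T .
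\]
The $\A_i$ commute. In the small theory without level, $A_i(1)$ is quantum multiplication by a deformation of $P_i$ \cite{IMT}. If $\tau=\sum_{i>\rho}Q_i\phi_i$, then $(1-A_i(1))/Q_i$ deforms multiplication by $\phi_i$. Thus the vacua also see classes which are not generated by line bundles.

\subsection{Invertible twisting}\label{Twisting}

Write $E=E'-E''$ with $E',E''$ globally generated vector bundles. This is possible because every vector bundle is a subbundle of a sum of very ample line bundles. Put $\lambda_{-\mu}(V)=\sum_j(-\mu)^j\bigwedge^jV$. The superscript ``tw'' refers to the theory twisted by
\[
\lambda_{-\mu_1}\big((E'_{0,k,d})^\vee\big)\otimes\lambda_{-\mu_2}\big(E''_{0,k,d}\big),
\]
with the correspondingly twisted pairing and no level structure. It is defined over $\C[[Q,\mu]]$, with $\Psi^m\mu_j=\mu_j^m$.

\begin{proposition}[{\cite[Corollary 3]{GiventalXI}}]\label{qARR}
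We have $\Box\,\cL^{X,\tw}=\cL^X$, where $\Box$ is multiplication by an element of $K\otimes\C(q)[[\mu]]$ which is congruent to $1$ modulo $(\mu)$.
\end{proposition}

\subsection{Adelic characterization}

Put $z=\log q$. The fake cone $\cL^{\fake}$ is defined like $\cL^X$, with Euler characteristics replaced by the integrals in the Hirzebruch formula. Its points are series whose coefficients are Laurent series in $z$. The ground ring below is $\C[[Q,\mu]]$, possibly with $\epsilon$ adjoined. All points considered are congruent to $1-q$ modulo its maximal ideal.

For a series $G(z,Q,\mu)$, write $G^{[m]}=G(mz,Q^m,\mu^m)$. Let $\psi$ be the $m$-th Adams operation on $K\otimes\C$, which is a ring automorphism. On vector-valued series, $\Psi^m$ acts by $G\mapsto\psi\,G^{[m]}$.

\begin{proposition}[{\cite{GT}, \cite[Theorem 1 and Section 3]{GiventalX}}]\label{Adelic}
Let $f\in\cL^X$.
\begin{itemize}
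\item[(a)] The expansion $f(e^z)$ lies on $\cL^{\fake}$. The tangent space $\cT$ at this point is a free module over the power series in $z$, and reduces to $K\otimes\C[[z]]$ modulo the maximal ideal.
\item[(b)] The space $\cT$ is preserved by the operators $\log P_i+zQ_i\partial_{Q_i}$.
\item[(c)] If $\zeta\neq1$ has order $m$, then $f(\zeta e^{z/m})$ lies in the span of $\Delta_\zeta\Psi^m(\cT)$ over the power series in $z$ with coefficients in the ground ring. Here $\Delta_\zeta$ is multiplication by a unit of $K\otimes\C[[z]]$ depending only on $X$ and $\zeta$.
\end{itemize}
\end{proposition}

Part (b) is usually stated for Novikov variables. For a parameter $Q_i$, it follows from the cone being overruled. Indeed, for $v\in\cT$ the point $f+\epsilon(1-q)v$ lies on the cone and has the same tangent space $\cT$, so its derivative in $Q_i$ lies in $\cT$.

\section{Curvature at Roots of Unity}\label{Curvature}

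\subsection{Statement of the theorem}

\begin{definition}\label{DefIsospectral}
Let $A_1,\dots,A_n$ be invertible matrices over $\Z[q^{\pm1}][[Q]]$, unipotent modulo $(Q)$, such that the operators $\A_i=A_i\sigma_i$ commute. For a root of unity $\zeta$ of order $m$, let $C_i(\zeta)$ be the $\Lambda[\zeta]$-linear operator $\A_i^m|_{q=\zeta}$. The system is \emph{isospectral} if, for every $\zeta$ and indeterminates $y,c_1,\dots,c_n$,
\begin{equation}\label{Isospectral}
\det\Big(y-\sum_ic_i\,C_i(\zeta)\Big)=\det\Big(y-\sum_ic_i\,A_i(1)\Big)\Big|_{Q\mapsto Q^m}.
\end{equation}
\end{definition}

Equation (\ref{Isospectral}) says that the two commuting families have the same joint eigenvalues, with the same multiplicities.

\begin{theorem}\label{TheoremIsospectral}
For every $X$, $E$ and $\tau$, the matrices $A_i$ have entries in $\Z[q][[Q]]$ and form an isospectral system.
\end{theorem}

Without level structure, the absence of poles goes back to \cite{GT,IMT}. We recover it along the way.

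\subsection{Proof of the theorem}

\emph{Step I: the twisted theory.} Put $\widetilde T=\Box\,T^{\tw}$. Since $\Box$ commutes with $P_i\sigma_i$, we have $A_i^{\tw}=\widetilde T^{-1}P_i\sigma_i(\widetilde T)$. Let $f=\Box\J^{\tw}(\tau)$. By Proposition \ref{qARR}, the point $f+\epsilon\widetilde T\phi$ lies on $\cL^X$ for every $\phi\in K$.

By Proposition \ref{Adelic}(a), the columns of $\Theta=\widetilde T(e^z)$ lie in the tangent space $\cT$ at $f$. They form a basis, as $\Theta\equiv1$ modulo $(Q,\mu)$. Exponentiating (b), we obtain for every $s\in\Q$
\begin{equation}\label{Fractional}
P_i^s\,e^{szQ_i\partial_{Q_i}}(\Theta)=\Theta\,B_{i,s},\qquad B_{i,s}\in\End(K)\otimes\C[[z,Q,\mu]].
\end{equation}
In particular, $A_i^{\tw}(e^z)=B_{i,1}$ is regular at $q=1$.

Now let $\zeta\neq1$ have order $m$, and put $q=\zeta e^{z/m}$. Apply (c) to $f+\epsilon\widetilde T\phi$. Since $\Psi^m\epsilon=0$, the coefficient of $\epsilon$ gives
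\[
\widetilde T(q)=\Delta_\zeta\,\psi\,\Theta^{[m]}\,U,\qquad U\in\End(K)\otimes\C[[z,Q,\mu]].
\]
The matrix $U$ is invertible, because it reduces to $(\Delta_\zeta\psi)^{-1}$ modulo $(Q,\mu)$.

The shift $\sigma_i$ multiplies $Q_i^m$ by $e^z$, and $P_i\psi=\psi P_i^{1/m}$. Hence (\ref{Fractional}) gives, for $k\geq1$,
\[
P_i^k\sigma_i^k\big(\psi\,\Theta^{[m]}\big)=\psi\,\Theta^{[m]}\,B_{i,k/m}^{[m]} ,
\]
and therefore
\[
(\A_i^{\tw})^k=U^{-1}\,B_{i,k/m}^{[m]}\,\sigma_i^k(U)\,\sigma_i^k .
\]
For $k=1$, this shows that $A_i^{\tw}$ is regular at $\zeta$. For $k=m$ and $z=0$, it becomes
\[
C_i^{\tw}(\zeta)=U(0)^{-1}\,\Big(A_i^{\tw}(1)\big|_{Q\mapsto Q^m,\ \mu\mapsto\mu^m}\Big)\,U(0).
\]
The matrix $U(0)$ does not depend on $i$. So (\ref{Isospectral}) holds in the twisted theory, with $\mu\mapsto\mu^m$ on the right.

\emph{Step II: the level structure.} As $E'$ is globally generated, $E'_{0,k,d}$ is a vector bundle which surjects onto $\ev_0^*E'$. The kernel $V'$ has rank $e'(d)=\langle c_1(E'),d\rangle$. Define $V''$ and $e''(d)$ in the same way. Taking the twisted pairing into account, $T^{\tw}$ is given by (\ref{DefT}) with $\mathcal D$ replaced by
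\[
\lambda_{-\mu_1}(V'^{\vee})\otimes\lambda_{-\mu_2}(V'').
\]
This is a polynomial in $(\mu_1,\mu_2)$ of bidegree $(e'(d),e''(d))$, and its top coefficient is $\mathcal D$.

Consider the series supported on effective classes whose terms of curve class $d$ have bidegree at most $(e'(d),e''(d))$ in $\mu$. They form a ring, which contains the entries of $T^{\tw}$ and of its inverse. Extracting the coefficient of $\mu_1^{e'(d)}\mu_2^{e''(d)}$ in each degree is a ring homomorphism. It commutes with the $\sigma_i$ and with $(Q,\mu)\mapsto(Q^m,\mu^m)$, and it sends $T^{\tw}$ to $T$. Therefore $A_i$ is regular at all roots of unity, and (\ref{Isospectral}) holds.

Each coefficient of $A_i$ is now a rational function of $q$ without finite poles, hence a polynomial. It has integer coefficients, since the expansions of $T^{\pm1}$ at $q=0$ do. Finally $A_i\equiv P_i$ modulo $(Q)$, and $P_i$ is unipotent. \qed

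\subsection{Change of variables}\label{Change}

From now on we use only Definition \ref{DefIsospectral}. For $w\in\Z^n$, write $\A^w=\prod_i\A_i^{w_i}$, and similarly $\sigma^w$, $A(1)^w$ and $x^w$. We make two remarks.

First, the coordinates of all vacua generate a torsion-free multiplicative group. Indeed, they are units integral over $\Lambda$, and they reduce to $1$ modulo a prime lying over $(Q)$. The residue ring has characteristic zero, so reduction is injective on roots of unity.

Second, consider a substitution $Q_i=\prod_jt_j^{M_{ij}}$ by non-constant monomials in any number of variables. The operators $\prod_i\A_i^{M_{ij}}$ define a system with shifts $t_j\mapsto qt_j$. Its curvatures are the same monomials in the old curvatures, so it is again isospectral. Suppose $M$ is square and non-singular. Then a vacuum $x$ gives the vacuum $x'_j=\prod_ix_i^{M_{ij}}$, which has the same multiplicity by the first remark, and
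\[
\sum_j\log x'_j\;d\log t_j=\sum_i\log x_i\;d\log Q_i .
\]

\section{Dilogarithms}

\subsection{Power series expansion}

\begin{lemma}\label{Chart}
There are a monomial substitution, a number field $L$ and an integer $N$ such that the coordinates of all vacua lie in $1+(t)\cO_L[1/N][[t]]$.
\end{lemma}

\begin{proof}
Let $g\in\Lambda[y]$ be the monic square-free part of $\prod_i\det(y-A_i(1))$. A generic positive weight selects a unique lowest monomial of the discriminant of $g$, and nearby weights select the same one. Take the columns of $M$ in this open cone of weights. The discriminant then becomes a monomial times a unit of $\Q[[t]]$. By the Abhyankar--Jung theorem \cite{PR}, all roots of $g$ lie in $\overline\Q[[t]]$ once $M$ is replaced by a multiple. Their constant terms equal $1$.

For a root $y$, the element $g'(y)$ divides the discriminant. Thus $g'(y)=t^u(c+\cdots)$ with $c\neq0$. Let $y_k$ be the homogeneous part of $y$ of degree $k$. For $k>|u|$, Taylor's formula shows that $-c\,t^uy_k$ is the part of degree $k+|u|$ of $g(y_0+\dots+y_{k-1})$. So all coefficients of $y$ lie in the ring generated by $1/c$ and finitely many algebraic numbers.
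\end{proof}

\subsection{Norms and congruences}

Let $V$ be the ring of integers of a finite unramified extension of $\Q_p$, with Frobenius $\varphi$. We write $v$ for the $p$-adic valuation.

\begin{lemma}\label{NormLemma}
Let $b\in1+sV[[s]]$, and write $\log b=\sum_j\beta_js^j/j$. Suppose that for each $m=p^k$, $k\geq1$, there is $a\in1+sV[\zeta_m][[s]]$ with
\[
\prod_{i=0}^{m-1}a(\zeta_m^is)=b(s^m).
\]
Then $\beta_{pj}\equiv\varphi(\beta_j)$ modulo $(pj)^2V$ for all $j\geq1$.
\end{lemma}

\begin{proof}
Fix $m=p^k$. Let $G=V[q]/(q^m-1)$, and extend $\varphi$ to a Frobenius lift on $G$ by $\varphi(q)=q^p$. Lift $a$ to a series $\prod_{i\geq1}(1-c_is^i)$ with $c_i\in G$. Its logarithm is $\sum_j\alpha_js^j/j$, where $\alpha_j=-\sum_{i\mid j}i\,c_i^{j/i}$. This formula gives Dwork's congruence
\begin{equation}\label{Dwork}
\alpha_{pj}\equiv\varphi(\alpha_j)\pmod{pj\,G}.
\end{equation}
The hypothesis says that $\alpha_{mj}(\zeta_m)=\beta_j$.

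Fix $j_0$ prime to $p$. For $u\geq0$, put $f_u=\alpha_{p^{k+u}j_0}$ and $y_u=\beta_{p^uj_0}$. Since $f_u(\zeta_m)=y_u$ and $\Phi_m$ is irreducible over $V$, we can write
\[
f_u=y_u+\Phi_m(q)\,g_u(q),\qquad g_u=\sum_{0\leq e<m/p}g_{u,e}\,q^e .
\]
Recall that $\Phi_m=\sum_{i=0}^{p-1}q^{im/p}$. So $g_{u,e}$ is the coefficient of $q^e$ in $f_u$ for $e>0$, while $g_{u,0}$ is the coefficient of $q^{m/p}$. As $\varphi(\Phi_m)=p$ in $G$, the congruence (\ref{Dwork}) reads
\begin{equation}\label{Step}
f_{u+1}\equiv\varphi(y_u)+p\sum_{0\leq e<m/p}\varphi(g_{u,e})\,q^{pe}\pmod{p^{k+u+1}}.
\end{equation}

We claim that for $0<e<m$, the coefficient of $q^e$ in $f_u$ has valuation at least
\[
\min\big(2u+k-v(e),\ k+u\big).
\]
By (\ref{Dwork}), $f_0=\sum_{i=0}^kp^i\varphi^{k-i}(\gamma_i)$ for some $\gamma_i\in G$. The $i$-th term contains only exponents divisible by $p^{k-i}$, which proves the claim for $u=0$. In (\ref{Step}), both the coefficient and the exponent gain a factor of $p$. This gives the inductive step.

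Given $u$, choose $k\geq u+1$. The claim for $e=m/p$ gives $v(g_{u,0})\geq2u+1$ and $v(g_{u+1,0})\geq2u+2$. The constant term of (\ref{Step}) is
\[
y_{u+1}+g_{u+1,0}\equiv\varphi(y_u)+p\,\varphi(g_{u,0})\pmod{p^{k+u+1}}.
\]
Hence $y_{u+1}\equiv\varphi(y_u)$ modulo $p^{2u+2}$.
\end{proof}

\subsection{Proof of Theorem \ref{MainA}}

By Section \ref{Change}, we may assume $Q=t$. Take a prime $p\nmid N$ unramified in $L$, and let $V$ be a completion of $\cO_L$ above $p$. Let $m=p^k$, specialize $q=\zeta_m$, and put $S=V[\zeta_m][[t]]$. This ring is regular local, hence factorial.

By (\ref{Isospectral}), the joint generalized eigenspace of the curvatures for the eigenvalue $x(t^m)$ has dimension $r$ over $\Frac S$. It is preserved by every $\A^w$, since $\A^w$ commutes with the curvatures and $\sigma^w$ fixes $x(t^m)$. Its top exterior power is spanned by a vector $\xi\in\bigwedge^rK\otimes S$ with coprime coordinates. As $\A^w$ is a semilinear automorphism of $\bigwedge^rK\otimes S$, we have $\A^w\xi=a_w\xi$ for a unit $a_w\in S$. Iterating $m$ times,
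\begin{equation}\label{Norm}
\prod_{i=0}^{m-1}\sigma^{iw}(a_w)=x^{rw}(t^m).
\end{equation}
In particular $a_w(0)^m=1$. After dividing $a_w$ by its constant term, (\ref{Norm}) still holds, and $a_w(0)=1$.

Every $f\in1+(t)S$ is uniquely a product $\prod_{d\neq0}(1-c_dt^d)$ with $c_d\in V[\zeta_m]$. For a primitive vector $e\in\Z^n_{\geq0}$, put
\[
f_e(s)=\prod_{j\geq1}(1-c_{je}s^j).
\]
Then $\log f_e(t^e)$ is the part of $\log f$ supported on the ray through $e$. So $f\mapsto f_e$ is multiplicative, and (\ref{Norm}) gives
\[
\prod_{i=0}^{m-1}(a_w)_e\big(\zeta_m^{\,i\,w\cdot e}s\big)=(x^{rw})_e(s^m).
\]

If $w\cdot e=0$, the left side is an $m$-th power. The first non-zero coefficient of $(x^{rw})_e-1$, if there were one, would be divisible by every power of $p$. Thus $(x^{rw})_e=1$.

Now choose $w_0$ with $w_0\cdot e=1$, and put $b=(x^{rw_0})_e$. It follows that $(x^{rw})_e=b^{\,w\cdot e}$ for all $w$. Therefore the part of $r\sum_i\log x_i\,d\log t_i$ on this ray is $\log b(s)\,d\log s$, with $s=t^e$. Writing $\log b=\sum_j\beta_js^j/j$, this is the differential of
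\[
\sum_{j\geq1}\frac{\beta_j}{j^2}\,s^j .
\]
Summing over the rays proves (i). The series $b$ satisfies the hypothesis of Lemma \ref{NormLemma}, which proves (ii).

If $L=\Q$, M\"obius inversion gives $\Omega_{je}=j^{-2}\sum_{i\mid j}\mu(j/i)\beta_i$, where $\mu$ now denotes the M\"obius function. This is clearly $p$-integral when $p\nmid j$. When $p\mid j$, the non-zero terms pair up into differences $\pm(\beta_{pi}-\beta_i)$ with $v(pi)=v(j)$, so it is again $p$-integral. This proves (iii). \qed

\subsection{Proof of Theorem \ref{MainB}}

Put $F_m=F(\zeta_m)$ and $Z=F_m\otimes_{\Lambda,\Psi^m}\Lambda$. With $t_i=1\otimes Q_i$, we have
\[
Z=F_m[t_1,\dots,t_n]/(t_i^m-Q_i),
\]
an \'etale $F_m$-algebra of dimension $m^n$. Regard $Z$ as a $\Lambda$-algebra through the second factor, and specialize $q=\zeta_m$. The $\A_i$ then act $F_m$-linearly on $K\otimes Z$, and $\A_it_j=\zeta_m^{\delta_{ij}}t_j\A_i$.

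By (\ref{Isospectral}), $x$ is a joint eigenvalue of the $\A_i^m$ of multiplicity $r$ over every factor of $Z$. Its generalized eigenspace has dimension $rm^n$ over $F_m$, and is preserved by all $t_i$ and $\A_i$. The operators $\A_i^m-x_i$ are central and nilpotent on it. So it has a filtration whose quotients are modules over
\[
D=\bigotimes_{i=1}^nF_m\big\langle\A_i,t_i\big\rangle\big/\big(\A_i^m-x_i,\ t_i^m-Q_i,\ \A_it_i-\zeta_mt_i\A_i\big).
\]

The algebra $D$ is central simple of degree $m^n$. The dimension of any $D$-module is therefore a multiple of $m^n\operatorname{ind}(D)$. Hence $\operatorname{ind}(D)$ divides $r$, and $r[D]=0$ in the Brauer group. Up to sign, $[D]$ is the image of $\sum_i\{x_i,Q_i\}$ under the norm residue map $K_2(F_m)/m\to\operatorname{Br}(F_m)$. This map is injective by the Merkurjev--Suslin theorem \cite{MS}. \qed

\section{The Habiro Ring}

\subsection{Statement of the theorem}

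Let $R$ be an \'etale $\Lambda$-algebra. Put $R^{(m)}=R\otimes_{\Lambda,\Psi^m}\Lambda$, which is \'etale over $\Lambda$ through the second factor, and write $y^{(m)}=y\otimes1$ for $y\in R$. Let $\widehat R_m$ be the $\Phi_m$-adic completion of $R^{(m)}[q]$. For a prime $p$, let $\widehat R_{m,p}$ be its $(p,\Phi_m)$-adic completion.

Since $\Psi^p$ lifts Frobenius, relative Frobenius is a $\Lambda$-linear isomorphism
\[
R^{(pm)}/p\longrightarrow R^{(m)}/p,\qquad y^{(pm)}\longmapsto(y^{(m)})^p .
\]
By \'etaleness it lifts uniquely to the $p$-adic completions. As $\Phi_{pm}\in(p,\Phi_m)$, we get a $\Lambda[q]$-algebra homomorphism $\varphi_p:\widehat R_{pm}\to\widehat R_{m,p}$.

\begin{definition}[\cite{GSWZ,Wagner}]\label{HabiroRing}
The Habiro ring $\cH_R$ consists of the collections $(f_m)\in\prod_{m\geq1}\widehat R_m$ such that $f_m=\varphi_p(f_{pm})$ in $\widehat R_{m,p}$ for all $m$ and $p$.
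\end{definition}

Modulo $\Phi_m$, the shift $\sigma_i$ fixes $\Psi^m(\Lambda)$. By \'etaleness it extends uniquely to an automorphism of $\widehat R_m$ fixing all $y^{(m)}$ modulo $\Phi_m$. The same uniqueness shows that these extensions commute with each other and with $\varphi_p$. Thus the $\A_i$ act on $K\otimes\cH_R$.

Now let $x$ be a vacuum of multiplicity $r$. By the first remark of Section \ref{Change}, for each other vacuum $x'$ the subgroup $\{w:x^w=x'^w\}$ has rank less than $n$. Choose $w$ outside these subgroups, and put $y_0=x^w$. Then
\[
\det\big(y-A(1)^w\big)=(y-y_0)^r\,g(y),\qquad g(y_0)\neq0 .
\]
Choose $\delta\neq0$ so that $R=\Lambda[x][1/\delta]$ is \'etale over $\Lambda$ and $g(y_0)$ is a unit in $R$.

We say that an idempotent is the \emph{Fitting projector} of a linear operator if it commutes with the operator, and the operator is nilpotent on its image and invertible on its kernel. There is at most one such idempotent. By (\ref{Isospectral}) and the Cayley--Hamilton theorem, $\A^{mw}-y_0^{(m)}$ has a Fitting projector $\overline\Pi_m$ modulo $\Phi_m$. It has rank $r$, and is a polynomial in $\A^{mw}$ with coefficients of the form $y^{(m)}$. Here is the precise form of Theorem \ref{MainC}.

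\begin{theorem}\label{TheoremHabiro}
There is a unique idempotent $\Pi=(\Pi_m)\in\End(K)\otimes\cH_R$ which commutes with all $\A_i$ and satisfies $\Pi_m\equiv\overline\Pi_m$ modulo $\Phi_m$ for all $m$.
\end{theorem}

\subsection{Proof of the theorem}

\begin{lemma}\label{Splitting}
Let $\sigma$ be an automorphism of a ring $S$. Suppose that $S$ is complete and separated for an ideal $I$ generated by finitely many $\sigma$-fixed elements, and that $\sigma$ is the identity modulo $I$. Let $\B$ be a $\sigma$-semilinear endomorphism of $K\otimes S$, with reduction $\overline B$. If $\overline B-y$ has a Fitting projector for some $y\in S/I$, then this projector lifts uniquely to an idempotent commuting with $\B$.
\end{lemma}

\begin{proof}
Lift the projector to any idempotent, and write $K\otimes S=M_1\oplus M_2$ accordingly. The shift $\sigma$ acts trivially on $I^k/I^{k+1}$. On off-diagonal matrices with values in $I^k/I^{k+1}$, consider the map
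\[
Y\longmapsto\overline BY-Y\overline B=(\overline B-y)Y-Y(\overline B-y).
\]
On each block it is the difference of two commuting operators, one nilpotent and one invertible. So it is bijective.

Suppose that the off-diagonal blocks of $\B$ vanish modulo $I^k$, with $k\geq1$. Conjugation by a suitable $1+Y$, with $Y\equiv0$ modulo $I^k$, then makes them vanish modulo $I^{k+1}$. The product of these conjugations converges, which proves existence.

Let $\Pi,\Pi'$ be two lifts. Then $Y=\Pi(1-\Pi')$ commutes with $\B$ and vanishes modulo $I$. If it vanishes modulo $I^k$, its class modulo $I^{k+1}$ is off-diagonal and lies in the kernel of the map above. Hence $Y=0$. Likewise $(1-\Pi)\Pi'=0$, so $\Pi=\Pi'$.
\end{proof}

Apply the lemma to $S=\widehat R_m$, $I=(\Phi_m)$ and $\B=\A^{mw}$. It gives a unique lift $\Pi_m$ of $\overline\Pi_m$ commuting with $\B$. The idempotent $\A_i\Pi_m\A_i^{-1}$ also commutes with $\B$. It also lifts $\overline\Pi_m$, because $\overline\Pi_m$ is a polynomial in $\overline B$ with $\sigma_i$-fixed coefficients. So $\Pi_m$ commutes with $\A_i$.

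It remains to check the gluing. Take $S=\widehat R_{m,p}$, $I=(p,\Phi_m)$ and $\B=\A^{pmw}$. Both $\Pi_m$ and $\varphi_p(\Pi_{pm})$ commute with $\B$. Modulo $I$, we have
\[
\A^{pmw}-\varphi_p\big(y_0^{(pm)}\big)=\big(\A^{mw}-y_0^{(m)}\big)^p .
\]
Thus both idempotents reduce to the Fitting projector of the same operator. By Lemma \ref{Splitting} they are equal. \qed

\subsection{Quantum dilogarithms}\label{AllOrders}

Fix positive integers $w_i$, and substitute $Q_i=t^{w_i}$. By Section \ref{Change}, $\A=\A^w$ becomes an isospectral system $A(q)\sigma$ in one variable, with $\sigma t=qt$. Let $\chi$ be the characteristic polynomial of $A(1)$, and suppose that it has a simple root $x\in\Z[1/N][[t]]$. Enlarge $N$ so that $\chi'(x)$ is a unit of $\Z[1/N]((t))$.

The proof of Theorem \ref{MainA} applies to this system. It gives
\[
x=\prod_{d\geq1}(1-t^d)^{-d\,\Omega_d},\qquad\Omega_d\in\Z[1/N].
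\]
We write $(y;q)_d=\prod_{j=0}^{d-1}(1-q^jy)$.

\begin{theorem}\label{WKB}
There are $\nu\in\Q$ and $h\in K\otimes\Z[1/N]((t))[[q-1]]$, non-zero at $q=1$, such that
\[
t^{\nu}\cdot\prod_{d\geq1}(t^d;q)_\infty^{-\Omega_d}\cdot h
\]
is formally fixed by $\A$. That is, $\A h=q^{-\nu}a_0h$, where $a_0=\prod_{d\geq1}(t^d;q)_d^{-\Omega_d}$.
\end{theorem}

\begin{proof}
Let $S=\Z[1/N]((t))[[q-1]]$. Lemma \ref{Splitting} gives an $\A$-stable summand of $K\otimes S$ of rank one. It is free, since $\Z[1/N]((t))$ is factorial. Let $\xi$ be a generator, and write $\A\xi=a\xi$. Then $u=a/a_0$ lies in $1+(q-1)S$.

Fix $p\nmid N$, and let $\zeta$ have order $m=p^k$. Elements of $S_p=\Z_p((t))[[q-1]]$ can be evaluated at $q=\zeta$, with values in the $p$-adic completion of $\Z_p[\zeta]((t))$. This completion is a discrete valuation ring. Put $\mathrm N_m(f)=\prod_{i=0}^{m-1}\sigma^if$.

The value $\mathrm N_m(a)(\zeta)$ is an eigenvalue of the curvature. Modulo the maximal ideal it equals $x^m=x(t^m)$, which is a simple root of the reduced characteristic polynomial by (\ref{Isospectral}) and the choice of $N$. So $\mathrm N_m(a)(\zeta)=x(t^m)$. Also
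\[
\mathrm N_m\big((t^d;q)_d\big)(\zeta)=(t^d;\zeta)_{md}=(1-t^{md})^d .
\]
Therefore $\mathrm N_m(u)(\zeta)=1$. The same statement for $\zeta^p$ implies $\mathrm N_m(u)(\zeta^p)=1$.

Let $\varphi$ be the Frobenius lift $(q,t)\mapsto(q^p,t^p)$ of $S_p$. Write
\[
\log u=\sum_jb_j(q)\,t^j,\qquad\Big(1-\frac\varphi p\Big)\log u=\frac1p\log\frac{u^p}{\varphi u}=\sum_jc_j(q)\,t^j ,
\]
where $b_j\in(q-1)\Q[[q-1]]$ and $c_j\in(q-1)\Z_p[[q-1]]$. Apply $\sum_{i=0}^{m-1}\sigma^i$ to the second identity, and evaluate at $\zeta$. As $\varphi$ commutes with $\sigma$, the two norm identities give
\[
m\sum_{m\mid j}c_j(\zeta)\,t^j=0 .
\]
So $c_j$ vanishes at every root of unity whose order is a power of $p$ dividing $j$. By Weierstrass division, $c_0=0$, and $1-q^j$ divides $c_j$ in $\Z_p[[q-1]]$ for $j\neq0$.

From $c_0=0$ we get $b_0(q^p)=p\,b_0(q)$, hence $b_0=-\nu\log q$ with $\nu\in\Q$. Put
\[
G_\pm=\sum_{\pm j>0}\frac{b_j\,t^j}{1-q^j}.
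\]
We have shown that $(1-\varphi/p)G_\pm$ is $p$-integral for every $p\nmid N$. By the Dieudonn\'e--Dwork lemma, $\exp G_\pm$ has coefficients in $\Z[1/N]$.

At $q=1$, the series $G_-$ is a polynomial $\sum_j\gamma_jt^{-j}$. For large $p$, the coefficient of $t^{-pj}$ in $(1-\varphi/p)G_-$ at $q=1$ is $-\gamma_j/p$. Thus $\gamma_j$ is divisible by all large primes, and vanishes. Hence $G_-$ is divisible by $q-1$, and $f=\exp G_+\cdot\exp G_-$ is a unit of $S$. It satisfies $\sigma(f)/f=q^{-\nu}/u$, so $h=f\xi$ has the required property.
\end{proof}

\subsection{An example}

Let $X=\mathbb P^1$, with no level structure and $\tau=0$. In the basis $1,\ 1-P$, the formula of \cite{GL} for the $\J$-function gives
\[
A=\begin{pmatrix}1&-Q\\-1&1\end{pmatrix}.
\]
With $Q=t^2$, the vacua are $1-t$ and $1+t$. Their potentials are
\[
-2\Li_2(t)\qquad\text{and}\qquad-2\Li_2(-t)=2\Li_2(t)-\Li_2(t^2).
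\]
Both are integral, although the two vacua collide modulo $2$.

For the vacuum $1-t$, we have $\overline\Pi_m=\big(1+t^m-C(\zeta_m)\big)/2t^m$. Its lower left entry is $1/2t$ for $m=1$, and $(3+\zeta_3t^2)/2t^3$ for $m=3$. These agree modulo $1-\zeta_3$, as Theorem \ref{TheoremHabiro} requires.

\end{document}
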